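\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[twr]{Remark}

\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\newcommand\R{\mathbb{R}}
\newcommand\B{\mathbb{B}}
\newcommand\E{\mathbb{E}}
\newcommand\CM{\mathcal{M}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Sharp Stability of the Blaschke-Kakutani Characterization of Ellipsoids in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a classical theorem of Blaschke and Kakutani, an $n$-dimensional real normed space is Euclidean if, for some $2\leq k\leq n-1$, each of its $k$-dimensional subspaces is the range of a projection of norm one. We determine what remains of this conclusion when the projections have norm at most $\lambda$. With $m=\min\{k,n-k+1\}$, the logarithm of the largest possible Banach-Mazur distance to the Euclidean space is, up to absolute constants,
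$$\min\left\{1,\frac{\sqrt{\log\lambda}+\log\lambda}{\log m}\right\}\log n$$
for all $n$, $k$ and $\lambda$. If all subspaces are $\lambda$-complemented and $n\geq3$, we bound the distance by $1+C\sqrt{\lambda-1}+C(\lambda-1)^2$, with $C$ independent of the dimension. Thus, Kalton's almost isometric estimate and the Kadets-Mityagin estimate in the complemented subspace theorem, both known for infinite-dimensional spaces, hold up to constants in every finite dimension $n\geq 3$. We also show that a space attains John's bound $\sqrt n$ up to a constant factor precisely when one of its subspaces has relative projection constant of order $\sqrt n$. The proofs combine Ader's characterization of distance ellipsoids with a discrete parallel transport on the Grassmannian and a variant of the quotient of subspace theorem.
\end{abstract}

\section{Introduction}

Let $K\subseteq\R^n$ be an \emph{origin symmetric convex body}, that is, the unit ball of a norm $\|\cdot\|_K$. We write $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $\B^n$ for the Euclidean norm, inner product and unit ball, and use the symbols $\|\cdot\|_K$ and $\|\cdot\|$ for the corresponding operator norms as well. The \emph{Banach-Mazur distance} from $K$ to the Euclidean ball is
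$$d(K)=d_{BM}(K,\B^n)=\min\{\rho\geq1:\ \B^n\subseteq T(K)\subseteq\rho\B^n\},$$
where $T$ ranges over the invertible linear operators. John's theorem \cite{john} gives $d(K)\leq\sqrt n$. We refer to \cite{lassakszarek,tomczak} for general background.

The \emph{relative projection constant} $\lambda(E,K)$ of a linear subspace $E\subseteq\R^n$ is the least value of $\|P\|_K$ among the linear projections $P$ onto $E$. We put
$$\lambda_k(K)=\sup\{\lambda(E,K):\ \dim E=k\}\quad\text{and}\quad\lambda(K)=\max_{1\leq k\leq n}\lambda_k(K).$$
Orthogonal projections show that $\lambda(K)\leq d(K)$. The converse in the isometric case is one of the basic characterizations of ellipsoids. It is due to Kakutani \cite{kakutani} and is the polar form of Blaschke's theorem on planar shadow boundaries \cite{blaschke}.

\begin{twr}[Blaschke-Kakutani characterization]
\label{thm:bk}
Let $K\subseteq\R^n$ be an origin symmetric convex body and let $2\leq k\leq n-1$. If $\lambda_k(K)=1$, then $K$ is an ellipsoid.
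\end{twr}

Quantitative forms of this statement have a long history. Let $X$ be an infinite-dimensional Banach space in which every finite-dimensional subspace is the range of a projection of norm at most $\lambda$. Lindenstrauss and Tzafriri \cite{lt} solved the complemented subspace problem by showing that the distance from $X$ to a Hilbert space is at most $C\lambda^4$. The bound was improved to $C\lambda^2$ in the paper \cite{km} of Kadets and Mityagin, who also asked what happens as $\lambda\to1$. Kalton \cite{kalton} answered this question $35$ years later with the estimate $1+C\sqrt{\lambda-1}$ for $\lambda\leq2$, whose order is optimal.

The infinite dimension matters in these results. Through Dvoretzky's theorem, it supplies almost Euclidean subspaces that are as large as any finite-dimensional subspace under examination. In dimension $n$, the same theorem only guarantees subspaces of dimension about $\log n$. Figiel, Lindenstrauss and Milman \cite{flm} nevertheless bounded $d(K)$ by a constant times a power of $\lambda(K)$, though with a much larger exponent. Finite-dimensional versions were investigated further in \cite{kalton}, and Gruber \cite{gruber} proved a stability version of Blaschke's theorem in fixed dimension. As far as we know, neither the estimate of Kalton nor that of Kadets and Mityagin has been available for finite-dimensional spaces with constants independent of the dimension.

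Our main result is a quantitative form of Theorem~\ref{thm:bk} that is sharp in all three parameters simultaneously. As in that theorem, the assumption concerns subspaces of one dimension only.

\begin{twr}
\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $2\leq k\leq n-1$ and $\lambda\geq1$, and put
$$m=\min\{k,n-k+1\},\qquad \Phi(n,k,\lambda)=\min\left\{1,\frac{\sqrt{\log\lambda}+\log\lambda}{\log m}\right\}\log n.$$
\begin{enumerate}[(i)]
\item Every origin symmetric convex body $K\subseteq\R^n$ with $\lambda_k(K)\leq\lambda$ satisfies $\log d(K)\leq C\,\Phi(n,k,\lambda)$.
\item Some origin symmetric convex body $K\subseteq\R^n$ with $\lambda_k(K)\leq\lambda$ satisfies $\log d(K)\geq c\,\Phi(n,k,\lambda)$.
\end{enumerate}
\end{twr}

For example, let $\lambda=1+\eps$ with $\eps\leq1$. If all planes, or all hyperplanes, are $\lambda$-complemented, then $d(K)\leq n^{C\sqrt\eps}$, and the growth with $n$ cannot be avoided. The stability becomes dimension-free precisely when both $k$ and $n-k+1$ are at least a fixed power of $n$. In the middle dimension we also obtain an explicit exponent for large $\lambda$.

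\begin{twr}
\label{thm:half}
There is an absolute constant $C>0$ such that for every $n\geq3$ and every origin symmetric convex body $K\subseteq\R^n$ with $\lambda_{\lceil n/2\rceil}(K)\leq\lambda$ we have
$$d(K)\leq1+C\sqrt{\lambda-1}+C(\lambda-1)^2.$$
\end{twr}

The distance from a Banach space to a Hilbert space is the supremum of the distances of its finite-dimensional subspaces \cite{joichi}. Therefore, for real scalars and up to the value of the constant, Theorem~\ref{thm:half} contains both infinite-dimensional estimates recalled above.

Our starting point is the paper of Grundbacher and Kobos \cite{gk}, who extended a characterization of distance ellipsoids by Ader \cite{ader} to all dimensions and used it to study the bodies with $d(K)=\sqrt n$. For $n\leq3$ these are the parallelotopes and cross-polytopes, while for $n\geq4$ there are infinitely many affine classes of them. The same tool yields a description of all bodies for which $d(K)$ has the order $\sqrt n$.

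\begin{twr}
\label{thm:extremal}
There is an absolute constant $c>0$ such that every origin symmetric convex body $K\subseteq\R^n$ satisfies
$$\frac{c\,d(K)}{1+\log\left(n/d(K)^2\right)}\leq\lambda(K)\leq d(K).$$
In particular, $d(K)$ is of order $\sqrt n$ if and only if $\lambda(K)$ is.
\end{twr}

In Section~\ref{sec:ader}, we collect the facts that reduce Theorem~\ref{thm:main}~(i) to the cases $n=2k$ and $(n,k)=(3,2)$. Section~\ref{sec:small} treats these cases for $\lambda$ close to $1$ and is the heart of the paper. Section~\ref{sec:large} deals with large $\lambda$ and contains the proof of Theorem~\ref{thm:extremal}. Theorems~\ref{thm:main} and~\ref{thm:half} are proved in Section~\ref{sec:final}.

Throughout, $K$ is an origin symmetric convex body, $K^\circ$ is its polar and $\bd(K)$ is its boundary. We have $d(K^\circ)=d(K)$. The orthogonal projection onto a subspace $U$ is denoted by $\Pi_U$. The \emph{section} $K\cap U$ and the \emph{shadow} $\Pi_U(K)$ are regarded as convex bodies in $U$. The \emph{trace norm} $\|H\|_1$ of a matrix is the sum of its singular values. The letters $c,C$ stand for positive absolute constants that may change from line to line, and the constants implied by $O(\cdot)$ are absolute too. For operators, $O(\cdot)$ refers to the Euclidean operator norm.

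\section{Ader Decompositions, Sections and Shadows}
\label{sec:ader}

In this section, we describe how $d(K)$ and $\lambda_k(K)$ are related to the corresponding quantities for sections and shadows. We first recall the part of Ader's characterization that we need.

\begin{twr}[Ader \cite{ader}; Grundbacher and Kobos \cite{gk}]
\label{thm:ader}
Suppose that $\B^n\subseteq K\subseteq d\B^n$, where $d=d(K)$. Then there are points $y^1,\ldots,y^N\in\bd(K)\cap\bd(d\B^n)$ and $z^1,\ldots,z^M\in\bd(K)\cap\bd(\B^n)$, with $N,M\geq1$ and $N+M\leq\frac{n(n+1)}2+1$, and weights $\alpha_i,\beta_j>0$ such that
\begin{equation}
\label{eq:ader}
A:=\sum_{i=1}^N\alpha_iy^i(y^i)^T=\sum_{j=1}^M\beta_jz^j(z^j)^T.
\end{equation}
\end{twr}

We always normalize an \emph{Ader decomposition} \eqref{eq:ader} by $\tr(A)=1$, so that
\begin{equation}
\label{eq:weights}
\sum_{i=1}^N\alpha_i=\frac1{d^2}\quad\text{and}\quad\sum_{j=1}^M\beta_j=1.
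\end{equation}
Note that $z^j\in K^\circ$, since any hyperplane supporting $K$ at $z^j$ also supports $\B^n$.

The following estimate and the idea of its proof are due to Figiel, Lindenstrauss and Milman \cite{flm}. It is essential for us that no constant factor appears in it, so we include the short derivation from \eqref{eq:ader}.

\begin{lem}
\label{lem:flm}
Let $2\leq r\leq n$ and $s=\lceil2\log n/\log r\rceil$. Suppose that $d(L)\leq D$ for all $r$-dimensional sections $L$ of $K\subseteq\R^n$, or for all its $r$-dimensional shadows. Then $d(K)\leq D^{2s}$. In particular, $d(K)\leq D^8$ if $r\geq n/2$.
\end{lem}

\begin{proof}
By polarity, it suffices to consider sections. Let $\xi_i$ be independent random signs. For every integer $t\geq1$ and every family of at most $r^t$ vectors $x^i$, we have
\begin{equation}
\label{eq:type}
D^{-2t}\sum_i\|x^i\|_K^2\leq\E\Big\|\sum_i\xi_ix^i\Big\|_K^2\leq D^{2t}\sum_i\|x^i\|_K^2.
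\end{equation}
For $t=1$, this follows from the assumption and the parallelogram law. For the inductive step, split the vectors into $r$ groups of size at most $r^{t-1}$, multiply the sum over each group by a new independent sign, and apply the case $t=1$ to the new signs. Conditioning on absolute values shows that \eqref{eq:type} remains true for independent standard Gaussian variables $\xi_i$.

Now put $K$ in the position of Theorem~\ref{thm:ader}. The Gaussian vectors $\sum_i\xi_i\sqrt{\alpha_i}y^i$ and $\sum_j\xi_j\sqrt{\beta_j}z^j$ have the same covariance, and hence the same distribution. Since $N,M\leq n^2\leq r^s$, we get $D^{-2s}\leq D^{2s}d^{-2}$ from \eqref{eq:weights} and \eqref{eq:type}. Finally, $r\geq n/2$ implies $n\leq r^2$ and $s\leq4$.
\end{proof}

\begin{lem}
\label{lem:inherit}
Let $U\subseteq\R^n$ be a subspace of codimension $j$. If $k\leq n-j$, then $\lambda_k(K\cap U)\leq\lambda_k(K)$. If $k>j$, then $\lambda_{k-j}(\Pi_U(K))\leq\lambda_k(K)$.
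\end{lem}

\begin{proof}
The first inequality follows by restricting projections to $U$. For the second, let $E\subseteq U$ have dimension $k-j$ and let $P$ be a projection onto $E+U^\perp$. As $P$ fixes $U^\perp$, we have $\Pi_UP\Pi_U=\Pi_UP$. Thus, $\Pi_UP|_U$ is a projection onto $E$ that maps $\Pi_U(K)$ into $\|P\|_K\Pi_U(K)$.
\end{proof}

\section{Symmetric Convex Bodies With Almost Contractive Projections}
\label{sec:small}

We call a pair $(n,k)$ \emph{balanced} if $(n,k)=(3,2)$ or $n=2k\geq4$. The goal of this section is the following result.

\begin{twr}
\label{thm:small}
There are absolute constants $\eps_0,C_1>0$ such that if $(n,k)$ is balanced, $0<\eps\leq\eps_0$, and $K\subseteq\R^n$ satisfies $\lambda_k(K)\leq1+\eps$, then $d(K)\leq1+C_1\sqrt\eps$.
\end{twr}

The idea is to move a subspace through the Grassmannian in about $\eps^{-1/2}$ small steps, projecting each time onto the next subspace. The resulting map is almost contractive, and so is the map obtained by moving backwards. The two maps turn out to be almost inverse to each other, so both are almost isometric. This provides enough almost isometries to average over. Links between Theorem~\ref{thm:bk} and isometries of nearby sections are also central to the work of Ivanov, Mamaev and Nordskova \cite{imn} in the exact case.

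The argument requires $K$ to be fairly close to the ball already, a requirement that we remove at the end by induction. In the next two lemmas, we assume that
\begin{equation}
\label{eq:standing}
\|x\|\leq\|x\|_K\leq(1+\delta)\|x\|\ \text{ for }x\in\R^n,\qquad\lambda_k(K)\leq1+\eps,\qquad0<\sqrt\eps\leq\delta\leq\tfrac1{10}.
\end{equation}

\begin{lem}
\label{lem:basic}
Under the assumptions \eqref{eq:standing}, the following hold.
\begin{enumerate}[(i)]
\item The function $\varphi(x)=\|x\|_K-\|x\|$ is $\sqrt{3\delta}$-Lipschitz with respect to $\|\cdot\|$.
\item To each $k$-dimensional subspace $E$ one can assign a projection $P(E)$ onto $E$, depending continuously on $E$, such that $\|P(E)\|_K\leq1+2\eps$ and $\|P(E)-\Pi_E\|\leq\sqrt{3\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be the gradient of $\|\cdot\|_K$ at a point of differentiability $x$, and let $u=x/\|x\|$. Then $\|f\|\leq1+\delta$ and $\langle f,u\rangle=\|u\|_K\geq1$, so $\|f-u\|^2\leq(1+\delta)^2-1\leq3\delta$. Hence, the gradient of the Lipschitz function $\varphi$ has norm at most $\sqrt{3\delta}$ almost everywhere, which proves (i).

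Let $P_0$ be a projection onto $E_0$ with $\|P_0\|_K\leq1+\eps$. For $E$ in a neighborhood of $E_0$, the projection onto $E$ along $\ker P_0$ depends continuously on $E$ and has $K$-norm at most $1+2\eps$. A convex combination of projections onto $E$ is again a projection onto $E$, so a partition of unity gives a continuous choice $P(E)$ with the same bound. The block form of $P(E)$ with respect to $E\oplus E^\perp$ shows that
$$\|P(E)-\Pi_E\|^2=\|P(E)\|^2-1\leq(1+\delta)^2(1+2\delta^2)^2-1\leq3\delta.$$
This proves (ii).
\end{proof}

We say that a skew-symmetric matrix $Z$ is \emph{admissible} for a subspace $E$ if $\|Z\|\leq\pi$, $Z(E)\subseteq E^\perp$ and $Z(E^\perp)\subseteq E$. The next lemma constructs the transport along the path $e^{tZ}(E)$, $0\leq t\leq1$. Its proof uses no bound on the modulus of continuity of $P(\cdot)$.

\begin{lem}
\label{lem:transport}
Assume \eqref{eq:standing} and let $\dim E=k$. For every $Z$ admissible for $E$, there is a linear map $T_Z\colon E\to e^Z(E)$, depending continuously on $Z$, such that for all $x\in E$ we have
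\begin{equation}
\label{eq:transport}
\big|\|T_Zx\|_K-\|x\|_K\big|\leq C\sqrt\eps\,\|x\|\quad\text{and}\quad\|T_Zx-e^Zx\|\leq C\sqrt\delta\,\|x\|.
\end{equation}
\end{lem}

\begin{proof}
Let $N=\lceil\eps^{-1/2}\rceil$, $R=e^{Z/N}$, and $P_j=P(R^j(E))$ for $0\leq j\leq N$. Define
$$T_Z=P_NP_{N-1}\cdots P_1|_E\quad\text{and}\quad T'_Z=P_0P_1\cdots P_{N-1}|_{R^N(E)}.$$
Clearly, $T_Z$ is continuous in $Z$, and both maps have $K$-norm at most $(1+2\eps)^N=1+O(\sqrt\eps)$.

Since $R$ is orthogonal, $Q_j=R^{-j}P_jR^j$ is a projection onto $E$ of the form $\Pi_E+B_j$ with $\|B_j\|\leq\sqrt{3\delta}$. Consider the operators $F_j=Q_jR^{-1}|_E$ and $G_j=Q_jR|_E$ on $E$. Then
\begin{equation}
\label{eq:products}
T_Z=R^NF_NF_{N-1}\cdots F_1\quad\text{and}\quad T'_ZR^N|_E=G_0G_1\cdots G_{N-1}.
\end{equation}
We have $R^{\pm1}=I\pm Z/N+O(N^{-2})$, and $\Pi_EZ$ vanishes on $E$. Therefore, as operators on $E$,
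\begin{equation}
\label{eq:steps}
F_j=I-\frac1NB_jZ+O(N^{-2}),\qquad G_j=I+\frac1NB_jZ+O(N^{-2}).
\end{equation}
In particular, $F_N\cdots F_1=I+O(\sqrt\delta+1/N)$. As $1/N\leq\sqrt\eps\leq\delta$, this gives the second estimate in \eqref{eq:transport}.

The key point is that the same $B_j$ occurs in both formulas in \eqref{eq:steps}, so that $G_jF_j=I+O(N^{-2})$. Every product of at most $2N$ of the operators $F_j,G_j$ has norm $O(1)$. Hence, the operators $H_j=G_1\cdots G_jF_j\cdots F_1$, with $H_0=I$, satisfy $H_j-H_{j-1}=O(N^{-2})$, and so $H_{N-1}=I+O(1/N)$. The two unmatched factors $G_0$ and $F_N$ are $I+O(1/N)$. By \eqref{eq:products},
$$T'_ZT_Z=G_0G_1\cdots G_{N-1}F_NF_{N-1}\cdots F_1=H_{N-1}+O(1/N)=I+O(\sqrt\eps).$$
For a Euclidean unit vector $x\in E$, it follows that
$$\|x\|_K\leq\|T'_ZT_Zx\|_K+O(\sqrt\eps)\leq\|T_Zx\|_K+O(\sqrt\eps)\leq\|x\|_K+O(\sqrt\eps),$$
which is the first estimate in \eqref{eq:transport}.
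\end{proof}

Averaging directly over the maps $T_Z$ is not enough. The error $\sqrt\delta$ in \eqref{eq:transport}, multiplied by the Lipschitz constant of $\varphi$, has the order $\delta$ of the quantity that we want to bound. A degree argument removes the rotational part of this error and leads to the following self-improvement.

\begin{lem}
\label{lem:improve}
There are absolute constants $\delta_0,C_1>0$ with the following property. If $(n,k)$ is balanced, $\eps>0$, $\lambda_k(K)\leq1+\eps$ and $d(K)\leq1+\delta_0$, then $d(K)\leq1+C_1\sqrt\eps$.
\end{lem}

\begin{proof}
Let $\delta=d(K)-1$, and let $\delta_0\leq\frac1{10}$ be small enough for the estimates below. We may assume that $\delta\geq\sqrt\eps$ and, after a linear transformation, that \eqref{eq:standing} holds. Fix a $k$-dimensional subspace $E$. If $n=2k$, let $\CM$ be the set of all linear Euclidean isometries from $E$ onto $E^\perp$, which is a copy of the orthogonal group. If $(n,k)=(3,2)$, let $\CM$ be the circle of all reflections of the plane $E$ in lines through the origin.

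We claim that for every $W\in\CM$ there is a symmetric operator $S_W$ on $E$ such that
\begin{equation}
\label{eq:claim}
S_W=I+O(\delta)\quad\text{and}\quad\|WS_Wx\|_K=\|x\|_K+O(\sqrt\eps)\ \text{ for }x\in E,\ \|x\|=1.
\end{equation}
Suppose first that $n=2k$. For $V\in\CM$, the matrix $J=V\Pi_E-(V\Pi_E)^T$ is skew-symmetric and satisfies $J^2=-I$. Thus, $Z=\frac\pi2J$ is admissible for $E$, and $e^Z|_E=J|_E=V$. Consider the polar decomposition $T_Z=W(V)S(V)$, with $W(V)\in\CM$ and $S(V)$ positive definite. By \eqref{eq:standing} and the first estimate in \eqref{eq:transport}, all singular values of $T_Z$ are $1+O(\delta)$, that is, $S(V)=I+O(\delta)$. The second estimate then gives $\|W(V)-V\|=O(\sqrt\delta)$, which is less than $1$. The continuous map $V\mapsto W(V)$ is therefore homotopic to the identity of $\CM$, through the isometric factors of the invertible maps $(1-t)V+tW(V)$. It has degree one on each component of the closed manifold $\CM$, so it is surjective. This proves \eqref{eq:claim}.

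If $(n,k)=(3,2)$, we take a unit vector $a\in E$ and put $Zx=\pi\,a\times x$. Then $Z$ is admissible for $E$, and $e^Z|_E$ is the reflection $V_a$ in the line spanned by $a$. As before, the positive factor of $T_Z$ is $I+O(\delta)$, and its isometric factor defines a map from the unit circle of $E$ to $\CM$ that is homotopic to $a\mapsto V_a$. The latter map has degree $\pm2$. We again obtain surjectivity, and hence \eqref{eq:claim}.

Let $x\in E$ be a Euclidean unit vector. If $S=I+O(\delta)$, then $\|Sx\|=\langle Sx,x\rangle+O(\delta^2)$. By \eqref{eq:claim} and Lemma~\ref{lem:basic}~(i),
\begin{align*}
\|x\|_K&=\|S_Wx\|+\varphi(WS_Wx)+O(\sqrt\eps)\\
&=\langle S_Wx,x\rangle+\varphi(Wx)+O(\gamma),\qquad\text{where }\gamma=\sqrt\eps+\delta^{3/2}.
\end{align*}
Thus, for every $W\in\CM$, the function $x\mapsto\|x\|_K-\varphi(Wx)$ on the unit sphere of $E$ is within uniform distance $O(\gamma)$ of the linear space of quadratic forms. The distance to a subspace is a continuous convex function, so the same is true of the average of these functions over the invariant probability measure on $\CM$. For a random $W\in\CM$, the vector $Wx$ is uniformly distributed on a sphere that does not depend on $x$. The average of $\varphi(Wx)$ is therefore a constant, and a constant function on the sphere is itself a quadratic form. We conclude that there is a symmetric operator $S$ on $E$ with
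$$\|x\|_K=\langle Sx,x\rangle+O(\gamma)\quad\text{for }x\in E,\ \|x\|=1.$$
Since $\gamma\leq2\delta$, this forces $S=I+O(\delta)$. Consequently, $\|x\|_K=\|Sx\|+O(\gamma)$ on the unit sphere of $E$, and $d(K\cap E)\leq1+C\gamma$.

As $E$ was arbitrary, Lemma~\ref{lem:flm} gives $1+\delta\leq(1+C\gamma)^8$, and so $\delta\leq C\sqrt\eps+C\delta^{3/2}$. If $\delta_0$ is small enough, the last term is at most $\delta/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $\delta_0$ and $C_1$ be as in Lemma~\ref{lem:improve}. The function $\lambda_2$ is continuous on the Banach-Mazur compactum of three-dimensional symmetric convex bodies. By Theorem~\ref{thm:bk} and compactness, there is $\eps_0>0$ such that $\lambda_2(K)\leq1+\eps_0$ implies $d(K)\leq1+\delta_0$ for $K\subseteq\R^3$. Lemma~\ref{lem:improve} then settles the case $(3,2)$. We decrease $\eps_0$ so that
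$$(1+C_1\sqrt{\eps_0})^{64}\leq1+\delta_0$$
and treat the pairs $(2k,k)$ by induction on $k\geq2$.

Let $L$ be a section of $K$ of dimension $2k-1$. By Lemma~\ref{lem:inherit}, we have $\lambda_k(L)\leq1+\eps$. If $k=2$, then $d(L)\leq1+C_1\sqrt\eps$ by the case $(3,2)$. If $k\geq3$, then every $(2k-2)$-dimensional shadow $L'$ of $L$ satisfies $\lambda_{k-1}(L')\leq1+\eps$, so $d(L')\leq1+C_1\sqrt\eps$ by the induction hypothesis. Lemma~\ref{lem:flm} shows that $d(L)\leq(1+C_1\sqrt\eps)^8$. In both cases, another application of that lemma gives
$$d(K)\leq(1+C_1\sqrt\eps)^{64}\leq1+\delta_0.$$
Lemma~\ref{lem:improve} now restores the bound $d(K)\leq1+C_1\sqrt\eps$, which completes the induction.
\end{proof}

\section{Badly Complemented Subspaces From Ader Decompositions}
\label{sec:large}

We turn to bodies that are far from the ball. The main result of this section is the quadratic estimate.

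\begin{twr}
\label{thm:large}
For every $K\subseteq\R^n$ we have $d(K)\leq C\lambda_{\lceil n/2\rceil}(K)^2$.
\end{twr}

We use the standard trace bound for projection constants. If an operator $T=\sum_ix^i(g^i)^T$ maps a subspace $E$ into itself and $P$ is a projection onto $E$, then $\tr(T|_E)=\tr(TP)=\sum_i\langle Px^i,g^i\rangle$. Hence,
\begin{equation}
\label{eq:trace}
|\tr(T|_E)|\leq\lambda(E,K)\sum_i\|x^i\|_K\|g^i\|_{K^\circ}.
\end{equation}
The task is thus to find an operator with small nuclear norm and large real eigenvalues. That such operators detect non-Hilbertian spaces was discovered in \cite{jkmr}. As in \cite{km,lt}, we shall couple a non-Euclidean part of the space with a Euclidean one. To make room for both inside $\R^n$, we first show that the distance is witnessed by few vectors and functionals. Statements of this kind go back to Tomczak-Jaegermann (see \cite{tomczak}).

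\begin{lem}
\label{lem:few}
Let $n\geq20$ and $s=\lfloor n/10\rfloor$. There are $n\times s$ matrices $X$ and $G$, with columns $x^i$ and $g^j$, such that
$$\sum_{i=1}^s\|x^i\|_K^2\leq1,\qquad\sum_{j=1}^s\|g^j\|_{K^\circ}^2\leq1,\qquad\|G^TX\|_1\geq c\,d(K).$$
\end{lem}

\begin{proof}
The statement is invariant under linear transformations, so we may take a decomposition \eqref{eq:ader}. We use the sparsification theorem of Batson, Spielman and Srivastava \cite{bss}: if $A=\sum_iv^i(v^i)^T$ with $v^i\in\R^n$, then there are $t_i\geq0$, at most $4n$ of them non-zero, such that $A\preceq\sum_it_iv^i(v^i)^T\preceq9A$ in the positive semidefinite order. Applied to both sides of \eqref{eq:ader}, it gives new weights $\alpha'_i$ and $\beta'_j$. Taking traces shows that $\sum_i\alpha'_i\leq9/d^2$ and $\sum_j\beta'_j\leq9$.

Let $X_0$ and $G_0$ have as columns the non-zero vectors among $\frac d3\sqrt{\alpha'_i}\,y^i$ and $\frac13\sqrt{\beta'_j}\,z^j$, respectively. Since $y^i\in K$ and $z^j\in K^\circ$, these columns satisfy the first two required inequalities. Moreover, $X_0X_0^T\succeq\frac{d^2}9A$ and $G_0G_0^T\succeq\frac19A$. Hence, there are matrices $V_1,V_2$ of operator norm at most $1$ with $X_0V_1=\frac d3A^{1/2}$ and $G_0V_2=\frac13A^{1/2}$. It follows that
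$$\|G_0^TX_0\|_1\geq\tr(V_2^TG_0^TX_0V_1)=\frac d9.$$
Split the columns of each of $X_0$ and $G_0$ into at most $80$ groups of size at most $s$. One of the resulting blocks of $G_0^TX_0$ has trace norm at least $d/(9\cdot80^2)$. The two corresponding groups, padded with zero columns, form $X$ and $G$.
\end{proof}

The Euclidean part comes from a variant of Milman's quotient of subspace theorem \cite{milman}. We follow its well-known volumetric proof. The additional feature is that the vectors and the functionals can both be made to annihilate prescribed families.

\begin{lem}
\label{lem:qs}
Let $n\geq20$, $s\leq n/10$, and $x^1,\ldots,x^s,g^1,\ldots,g^s\in\R^n$. There are maps $w,f\colon\R^s\to\R^n$, not necessarily linear, such that for all $u,v\in\R^s$ and all $i$ we have
$$\|w(v)\|_K\leq C\|v\|,\qquad\|f(u)\|_{K^\circ}\leq C\|u\|,$$
$$\langle w(v),f(u)\rangle=\langle v,u\rangle,\qquad\langle w(v),g^i\rangle=\langle x^i,f(u)\rangle=0.$$
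\end{lem}

\begin{proof}
The statement is invariant under applying an invertible operator to $K$ and the $x^i$, and its inverse transpose to the $g^i$. By Milman's theorem on $M$-ellipsoids \cite[Chapter~7]{pisier}, we may therefore assume that
$$\vol(L\cap\B^n)\geq a^n\vol(\B^n)\quad\text{for }L\in\{K,K^\circ\},$$
where $a\in(0,1)$ is absolute. Let $U$ be a subspace of dimension $r\geq n/5$. Among parallel sections of a symmetric convex body, the central one has the largest volume, so $\vol(L\cap\B^n)\leq\vol(L\cap\B^n\cap U)\vol(\B^{n-r})$. Since $\B^r\times\B^{n-r}\subseteq\sqrt2\,\B^n$, we get
$$\vol(L\cap\B^n\cap U)\geq b^r\vol(\B^r),\qquad b=(a/\sqrt2)^5.$$
The polar of $L\cap\B^n\cap U$ in $U$ contains the unit ball and, by the Blaschke-Santal\'o inequality, has volume at most $b^{-r}\vol(\B^r)$. The volume ratio theorem \cite[Chapter~6]{pisier} states that such a body has a section of dimension $\lfloor r/2\rfloor$ contained in the ball of radius $\rho=(4\pi/b)^2$. Taking polars, we find $U'\subseteq U$ with
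\begin{equation}
\label{eq:vr}
\dim U'=\lfloor r/2\rfloor\quad\text{and}\quad\B^n\cap U'\subseteq\rho\,\Pi_{U'}(L\cap U).
\end{equation}

Let $U_0$ be the orthogonal complement of all the $x^i$ and $g^i$, so that $\dim U_0\geq4n/5$. Apply \eqref{eq:vr} to $K$ and $U_0$ to get $U_1$, and then to $K^\circ$ and $U_1$ to get $U_2$. Here $\dim U_1\geq\frac{2n}5-\frac12\geq\frac n5$ and $\dim U_2\geq\frac n5-\frac34\geq s$, so we may identify $\R^s$ with a subspace of $U_2$. Choose
$$w(v)\in\rho\|v\|(K\cap U_0)\ \text{ and }\ f(u)\in\rho\|u\|(K^\circ\cap U_1)$$
with $\Pi_{U_1}w(v)=v$ and $\Pi_{U_2}f(u)=u$. Both vectors lie in $U_0$. Finally, $f(u)\in U_1$ and $v\in U_2$ give $\langle w(v),f(u)\rangle=\langle v,f(u)\rangle=\langle v,u\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By John's theorem, we may assume $n\geq20$. Put $k=\lceil n/2\rceil$, take $X,G$ from Lemma~\ref{lem:few}, and then $w,f$ from Lemma~\ref{lem:qs}. Write the singular value decomposition
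$$H:=G^TX=\sum_{l=1}^r\sigma_la^l(b^l)^T,$$
where $r\leq s$, all $\sigma_l$ are positive, and $(a^l)$, $(b^l)$ are orthonormal systems. Then $\sigma:=\sum_l\sigma_l\geq c\,d(K)$. Define vectors in $\R^r\subseteq\R^s$ by $u^i=(\sqrt{\sigma_l}\,b^l_i)_{l\leq r}$ and $v^j=(\sqrt{\sigma_l}\,a^l_j)_{l\leq r}$. They satisfy
$$\langle v^j,u^i\rangle=H_{ji}\quad\text{and}\quad\sum_i\|u^i\|^2=\sum_j\|v^j\|^2=\sigma.$$
Let $F$ and $W$ be the matrices with columns $f(u^i)$ and $w(v^j)$. By Lemma~\ref{lem:qs}, we have $F^TX=G^TW=0$ and $F^TW=H^T$. The operator $T=XF^T+WG^T$ therefore satisfies
$$TXb^l=WHb^l=\sigma_lWa^l\quad\text{and}\quad TWa^l=XH^Ta^l=\sigma_lXb^l.$$
Thus, $Tp^l=\sigma_lp^l$ for $p^l=Xb^l+Wa^l$. The vectors $p^l$ are linearly independent, because $G^Tp^l=\sigma_la^l$.

The kernel of $T$ has dimension at least $n-2s\geq k$. Adding $k-r$ linearly independent vectors from it to $p^1,\ldots,p^r$, we span a $k$-dimensional $T$-invariant subspace $E$ with $\tr(T|_E)=\sigma$. By \eqref{eq:trace} and the Cauchy-Schwarz inequality,
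$$\sigma\leq C\lambda_k(K)\Big(\sum_i\|x^i\|_K\|u^i\|+\sum_j\|v^j\|\|g^j\|_{K^\circ}\Big)\leq2C\lambda_k(K)\sqrt\sigma.$$
Together with $\sigma\geq c\,d(K)$, this proves the theorem.
\end{proof}

When $d(K)$ is close to $\sqrt n$, no auxiliary Euclidean part is needed. Let $\Delta(K)$ be the maximum of $|\det(\langle x^i,g^j\rangle)_{i,j\leq r}|^{1/r}$ over all $1\leq r\leq n$, $x^i\in K$ and $g^j\in K^\circ$. This parameter, and its comparison with Euclidean distances up to a logarithm, come from the theory of weak Hilbert spaces \cite{pisier} (see also \cite{mnt}). Since \eqref{eq:trace} sees only the real parts of eigenvalues, relating it to projections on a real space takes an additional step.

\begin{lem}
\label{lem:det}
For every $K\subseteq\R^n$ we have $\Delta(K)\leq128\lambda(K)$.
\end{lem}

\begin{proof}
Let the columns of the $n\times r$ matrices $X$ and $G$ attain $\Delta=\Delta(K)$, and put $H=G^TX/\Delta$. Then $|\det H|=1$, and all principal minors satisfy $|\det H_S|\leq1$. For a diagonal matrix $D$ of signs, let $\zeta_1,\ldots,\zeta_r$ be the complex eigenvalues of $HD$, and let $p_D(z)=\det(I-zHD)$. The non-zero eigenvalues of $XDG^T$ are the numbers $\Delta\zeta_l$. Applying \eqref{eq:trace} to the real invariant subspaces belonging to the open right and left half-planes, we get
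\begin{equation}
\label{eq:realparts}
\Delta\sum_l|\re\zeta_l|\leq2r\lambda(K).
\end{equation}

Put $\mu_D=\prod_l\max\{1,|\zeta_l|\}$. By Jensen's formula, $\mu_D$ is the geometric mean of $|p_D|$ over the unit circle. The expansion of $p_D$ in principal minors shows that $\mu_D\leq2^r$. For uniformly random $D$, it also shows that $\E|p_D(z)|^2=\sum_S(\det H_S)^2$ for every $z$ with $|z|=1$. In particular, the value at $z=\mathrm i$ equals the average over the circle, which is at least $\E\mu_D^2$. We may thus fix $D$ such that
$$\prod_l|1+\zeta_l^2|=|p_D(\mathrm i)|^2\geq\mu_D^2.$$
Let $\eta_l=\zeta_l$ if $|\zeta_l|\leq1$, and $\eta_l=1/\zeta_l$ otherwise. The last inequality reads $\prod_l|1+\eta_l^2|\geq1$. For $|\eta|\leq1$ we have
$$|1+\eta^2|^2=(1-|\eta|^2)^2+4(\re\eta)^2\leq\exp\left(-|\eta|^2+4|\re\eta|\right).$$
Hence, $\sum_l|\eta_l|^2\leq4\sum_l|\re\eta_l|\leq4\sum_l|\re\zeta_l|$. On the other hand, $\prod_l|\zeta_l|=1$ gives $\prod_l|\eta_l|^2=\mu_D^{-4}\geq16^{-r}$, and so $\sum_l|\eta_l|^2\geq r/16$. Therefore $\sum_l|\re\zeta_l|\geq r/64$, and \eqref{eq:realparts} finishes the proof.
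\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extremal}]
Only the first inequality requires proof. Take a decomposition \eqref{eq:ader} and consider the matrix $H$ with entries $d\sqrt{\alpha_i\beta_j}\,\langle y^i,z^j\rangle$. Its non-zero singular values $\sigma_1\geq\sigma_2\geq\ldots$ are the non-zero eigenvalues of $dA$, so there are at most $n$ of them and their sum is $d$. By \eqref{eq:weights}, both $(d^2\alpha_i)$ and $(\beta_j)$ are probability vectors, so their $l$-th elementary symmetric functions are at most $1/l!$. By the Cauchy-Binet formula, $\sigma_l^{2l}$ is at most the sum of the squares of all $l\times l$ minors of $H$, which is at most $\Delta(K)^{2l}/(l!)^2$. Thus, $\sigma_l\leq e\Delta(K)/l$.

Since $|\langle y^i,z^j\rangle|\leq1$, we also have $\sum_l\sigma_l^2\leq1$, and hence $\sum_{l\leq d^2/4}\sigma_l\leq d/2$. Consequently,
$$\frac d2\leq\sum_{d^2/4<l\leq n}\frac{e\Delta(K)}l\leq e\Delta(K)\left(1+\log\frac{4n}{d^2}\right).$$
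It remains to apply Lemma~\ref{lem:det}.
\end{proof}

\section{The General Estimate and Its Sharpness}
\label{sec:final}

In this section, we combine the previous results and show that the estimate obtained is attained by the unit balls of $\ell_p^n$. Lewis \cite{lewis} proved that a $k$-dimensional subspace of $L_p$ has relative projection constant at most $k^{|1/2-1/p|}$. This bound is of first order in $p-2$, whereas we need one of second order. It follows from Lewis' change of density by interpolating an analytic family of operators.

\begin{lem}
\label{lem:lp}
Let $2\leq k\leq n-1$, $m=\min\{k,n-k+1\}$, and $2\leq p\leq4$. Let $K$ be the unit ball of $\ell_p^n$ and put $\tau=(\frac12-\frac1p)\log m$. Then
$$\log\lambda_k(K)\leq80\min\{\tau,\tau^2\}.$$
\end{lem}

\begin{proof}
We may assume $p>2$. Let $q$ be $p$ or its conjugate exponent, and let $U\subseteq\ell_q^n$ be a subspace of dimension $j\leq m$. We shall find a projection $P$ onto $U$ such that both $P$ and $I-P$ have norm at most $\exp(80\min\{\tau,\tau^2\})$. This suffices. Indeed, let $E\subseteq\ell_p^n$ have dimension $k$. If $k\leq n-k$, we take $U=E$. Otherwise, we take $U=E^\perp$ in the dual space, and then $(I-P)^T$ is a projection onto $E$.

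We may discard the coordinates on which $U$ vanishes, defining $P$ to be zero there. By Lewis' theorem \cite{lewis}, a multiplication operator maps the remaining space isometrically onto a space $L_q(\nu)$, with $\nu$ a probability measure, in such a way that the image of $U$ has an $L_2(\nu)$-orthonormal basis $h_1,\ldots,h_j$ with $\sum_ih_i^2=j$ everywhere. Let $P$ be the $L_2(\nu)$-orthogonal projection onto this image. From now on, we use complex scalars, which does not decrease operator norms. Every row of the kernel $\sum_ih_i(x)h_i(y)$ has $L_2(\nu)$-norm $\sqrt j$, so $P$ has norm at most $\sqrt j$ on $L_\infty(\nu)$ and on $L_1(\nu)$. By the Riesz-Thorin theorem,
\begin{equation}
\label{eq:riesz}
\max\{\|P\|_{L_r},\|I-P\|_{L_r}\}\leq1+m^{|1/2-1/r|}\quad\text{for }1\leq r\leq\infty.
\end{equation}
If $\tau\geq\frac14$, we take $r=q$ and conclude from $\log(1+e^\tau)\leq4\tau\leq16\min\{\tau,\tau^2\}$.

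Suppose now that $t:=4\tau<1$. Choose $r$ on the same side of $2$ as $q$ with $|\frac12-\frac1r|=\frac1{4\log m}$, which is possible since $4\log m>2$. Then $\frac1q=\frac{1-t}2+\frac tr$. For $Q\in\{P,I-P\}$, consider the bounded analytic family
$$Q_z=Q+\frac{z-t}{z+t}(I-Q)=I-\frac{2t}{z+t}(I-Q),\qquad0\leq\re z\leq1.$$
For $\re z=0$, the operator $Q_z$ is unitary on $L_2(\nu)$. For $\re z=1$, the estimate \eqref{eq:riesz} gives $\|Q_z\|_{L_r}\leq1+2t(1+e^{1/4})\leq1+5t$. As $Q_t=Q$, Stein's interpolation theorem \cite{stein} yields
$$\|Q\|_{L_q}\leq(1+5t)^t\leq e^{5t^2}=e^{80\tau^2},$$
as required.
\end{proof}

We can now prove the two main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\omega=\sqrt{\log\lambda}+\log\lambda$. The case $\lambda=1$ is Theorem~\ref{thm:bk}, so let $\lambda>1$. For balanced pairs, we have
\begin{equation}
\label{eq:balanced}
\log d(K)\leq C\omega.
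\end{equation}
This follows from Theorem~\ref{thm:small} if $\lambda\leq1+\eps_0$, and from Theorem~\ref{thm:large} otherwise. For a general pair $(n,k)$, Lemma~\ref{lem:inherit} shows that \eqref{eq:balanced} applies to
\begin{itemize}
\item all sections of dimension $r=2k$, if $k\leq n/2$,
\item all shadows of dimension $r=2(n-k)$, if $n/2<k\leq n-2$,
\item all shadows of dimension $r=3$, if $k=n-1$.
\end{itemize}
In each case $m\leq r\leq n$, so Lemma~\ref{lem:flm} gives $\log d(K)\leq6C\omega\log n/\log m$. Together with $d(K)\leq\sqrt n$, this proves (i).

For (ii), let $K$ be the unit ball of $\ell_p^n$, where
$$\frac12-\frac1p=\theta:=\min\left\{\frac14,\frac\omega{160\log m}\right\}.$$
Then $\tau=\theta\log m\leq\frac1{80}\max\{\sqrt{\log\lambda},\log\lambda\}$, so $\lambda_k(K)\leq\lambda$ by Lemma~\ref{lem:lp}. It is classical that $d(K)=n^\theta$ (see \cite{tomczak}), and hence $\log d(K)\geq\frac1{160}\Phi(n,k,\lambda)$.
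\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
For $k=\lceil n/2\rceil$, we have $m=k$ and $n\leq m^2$. If $\lambda\leq2$, Theorem~\ref{thm:main} gives $\log d(K)\leq C\sqrt{\lambda-1}$, and thus $d(K)\leq1+C\sqrt{\lambda-1}$ with a larger constant. If $\lambda\geq2$, Theorem~\ref{thm:large} gives $d(K)\leq C\lambda^2\leq4C(\lambda-1)^2$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also holds in Blaschke's form, in which the kernel of the projection is prescribed instead of its range. Indeed, $P$ has kernel $U$ if and only if $P^T$ has range $U^\perp$, and $\|P\|_K=\|P^T\|_{K^\circ}$. Thus, every subspace of codimension $k$ is the kernel of a projection of $K$-norm at most $\lambda$ precisely when $\lambda_k(K^\circ)\leq\lambda$.
\end{remark}

We close with a comment on the constants, which we have not tried to optimize. The only non-effective step is the choice of $\eps_0$ by compactness in dimension three. Any explicit modulus of stability in that one dimension, however weak, would make all constants effective. It would be interesting to find the best constant in front of $\sqrt{\lambda-1}$ as $\lambda\to1$, already for $n=3$.

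\end{document}
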